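\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Xc}{\mathcal X}
\newcommand{\vt}{\tilde v}
\newcommand{\ut}{\tilde u}
\newcommand{\tht}{\tilde\theta}
\newcommand{\pt}{\tilde p}
\newcommand{\st}{\tilde s}
\newcommand{\step}[1]{\medskip\noindent\emph{Step #1.}}

\title[From Navier--Stokes--Fourier to Euler]{Unconditional stability of Riemann shocks under vanishing dissipation: from Navier--Stokes--Fourier to Euler}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Riemann shocks of small amplitude for the one-dimensional full Euler system are stable and unique among vanishing dissipation limits of the Navier--Stokes--Fourier system. Up to a shift, the relative entropy of any viscous flow with respect to the shock is bounded by a constant times the sum of its initial value and the viscosity. The constant depends neither on time nor on the flow. The result covers constant viscosity and heat conductivity, every $\gamma>1$ and every upstream state. Previously, stability of this kind for a heat-conducting shock required Brenner's additional diffusion of mass. If the conductivity is $O(\theta)$ at absolute zero, we also obtain stability of every vacuum-free Riemann solution whose shocks are weak, with contact discontinuities and rarefactions of any size. The proof rests on an $\e$-regularity theorem in terms of the entropy production, and on a version of the method of $a$-contraction in which the shift jumps over the irregular part of the flow.
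\end{abstract}
\maketitle

\section{Introduction}
We study the full Euler system in Lagrangian mass coordinates,
\begin{equation}\label{Euler}
v_t-u_x=0,\qquad u_t+p_x=0,\qquad \Big(c_v\theta+\frac{u^2}2\Big)_t+(pu)_x=0,
\end{equation}
for an ideal polytropic gas:
\[
p=\frac{R\theta}{v},\qquad c_v=\frac R{\gamma-1},\qquad s=R\log v+c_v\log\theta,\qquad R>0,\quad\gamma>1.
\]
Here $v,u,\theta,s$ are the specific volume, velocity, temperature and entropy, and we write $U=(v,u,\theta)$.

By the relative entropy method of Dafermos and DiPerna \cite{D,DP}, Lipschitz solutions of \eqref{Euler} are stable among bounded entropy solutions. For shocks, the corresponding results assume that the competing solutions have locally bounded variation \cite{CFL} or strong traces \cite{KV16,LV,V16}. Limits of viscous flows with large data are not known to have these properties, or even to solve \eqref{Euler}. One would therefore like to prove stability for the viscous flows themselves, uniformly in the viscosity.

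Kang and Vasseur \cite{KV21,KVInv} did this for weak shocks of a barotropic gas with density-dependent viscosity. Their work has been extended to small BV solutions \cite{CKV}, to the isothermal gas \cite{EEKO}, and to nearly planar flows in two dimensions \cite{CCVW}. All these results use an effective velocity, which moves the diffusion to the mass equation. For the full Euler system, Eo, Eun and Kang \cite{EEK} proved stability of weak shocks among limits of the Brenner--Navier--Stokes--Fourier system. That model has a diffusion term in the mass equation from the outset. In \cite{EEK} the coefficients grow like $\theta^2$, and the mass diffusion must dominate the other two dissipative effects near the shock.

For the Navier--Stokes--Fourier system itself, convergence to shocks has been proved for specially constructed flows \cite{HWY}, for shock data \cite{HW}, and for perturbations that are small at the viscous scale \cite{W}. See also \cite{KVWNSF} for large-time behavior under small perturbations. Large perturbations have been treated for contact discontinuities and entropy waves, under various constitutive assumptions \cite{FLV,KVWCMP,VW}. To our knowledge the case of a shock has remained open. We settle it here for shocks of small amplitude.

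\subsection{Navier--Stokes--Fourier system}
For $\nu>0$ we consider
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&v_t-u_x=0,\\
&u_t+p_x=\nu\Big(\mu\frac{u_x}v\Big)_x,\\
&\Big(c_v\theta+\frac{u^2}2\Big)_t+(pu)_x=\nu\Big(\kappa(\theta)\frac{\theta_x}v+\mu\frac{uu_x}v\Big)_x .
\end{aligned}\right.
\end{equation}
We assume throughout that $\mu>0$ is constant and that $\kappa$ is smooth and positive on $(0,\infty)$, with
\begin{equation}\label{kappa}
\sup_{\theta>0}\kappa(\theta)<\infty,\qquad \inf_{\theta\ge1}\kappa(\theta)>0 .
\end{equation}
The main example is a constant $\kappa$.

Given end states $U_L,U_R$, let $U^\sharp$ be smooth, equal to $U_L$ for $x\le-1$ and to $U_R$ for $x\ge1$. We work with strong solutions in
\begin{multline*}
\Xc_T=\{U:\ U-U^\sharp\in C([0,T];H^1(\RR)),\ \ u_x,\theta_x\in L^2(0,T;H^1(\RR)),\\ \inf v>0,\ \inf\theta>0\}.
\end{multline*}
For the classical global theory with constant coefficients and large data, see \cite{K,KS}. Our results are a priori estimates, and no norm of $\Xc_T$ enters their constants.

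\subsection{Riemann shocks}
A Riemann shock is a solution $\bar U(x-\sigma t)$ of \eqref{Euler} with $\bar U(\xi)=U_\pm$ for $\pm\xi>0$, where $\sigma\ne0$ and $U_\pm$ satisfy the Rankine--Hugoniot and Lax conditions. Its amplitude is $\e=u_--u_+>0$. Its \emph{upstream state} is $U_+$ for a $3$-shock ($\sigma>0$) and $U_-$ for a $1$-shock ($\sigma<0$). The symmetry $(x,u)\mapsto(-x,-u)$ exchanges the two cases.

\subsection{Main results}
Let $\Phi(z)=z-1-\log z$. For $V=(\vt,\ut,\tht)$ we set
\begin{equation}\label{H}
H(U|V)=\frac{(u-\ut)^2}2+R\tht\,\Phi\Big(\frac v{\vt}\Big)+c_v\tht\,\Phi\Big(\frac\theta{\tht}\Big).
\end{equation}
This is the relative entropy multiplied by $\tht$.

\begin{theorem}\label{thm1}
For every state $U_*\in\RR^+\times\RR\times\RR^+$ there is $\e_0(U_*)>0$ with the following property. Let $\bar U$ be a Riemann shock with upstream state $U_*$ and amplitude at most $\e_0(U_*)$. Let $0<\nu\le T$, let $U^\nu\in\Xc_T$ be any solution of \eqref{NSF} with the same end states, and put
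\[
\Ec=\nu+\int_\RR H\big(U^\nu(0,x)|\bar U(x)\big)dx .
\]
Then there is a shift $X\in BV(0,T)$ such that, for all $t\in[0,T]$,
\begin{equation}\label{main1}
\int_\RR H\big(U^\nu(t,x)|\bar U(x-X(t))\big)dx\le C\Ec,\qquad |X(t)-\sigma t|\le C\big(\Ec+\sqrt{t\Ec}\big).
\end{equation}
The constant $C$ depends only on $R,\gamma,\mu,\kappa$ and the shock.
\end{theorem}

\begin{remark}
(1) It follows that $\int H(U^\nu(t,x)|\bar U(x-\sigma t))dx\le C(\Ec+\sqrt{t\Ec})$. If the initial relative entropy tends to zero with $\nu$, at any rate, then the whole family $U^\nu$ converges strongly to the shock. Thus the shock is unique and stable among vanishing dissipation limits.

(2) The data need not be prepared, small, or uniformly bounded. Their derivatives and their distance from vacuum may depend on $\nu$ in any way.

(3) The viscous profile shows that the term $\nu$ in $\Ec$ is of optimal order.
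\end{remark}

\begin{theorem}\label{thm2}
Let $\bar U(t,x)$ be a self-similar Riemann solution of \eqref{Euler} without vacuum. Assume that each of its shocks, if there are any, satisfies the amplitude condition of Theorem \ref{thm1}. Let $0<\nu\le T$, let $U^\nu\in\Xc_T$ solve \eqref{NSF} with the same end states, and put
\[
m=1+\sup_{t,x}\frac{\kappa(\theta^\nu)}{\theta^\nu},\qquad \Ec=\int_\RR H\big(U^\nu(0)|\bar U(0)\big)dx+\nu m+\sqrt{\nu mT}.
\]
Then, with $C$ depending only on $R,\gamma,\mu,\kappa$ and $\bar U$,
\begin{equation}\label{main2}
\sup_{0\le t\le T}\int_\RR H\big(U^\nu(t)|\bar U(t)\big)dx\le C\big(\Ec+\sqrt{T\Ec}\big).
\end{equation}
\end{theorem}

\begin{remark}
The contact discontinuity and the rarefactions may be arbitrarily strong. If $\kappa(\theta)=O(\theta)$ as $\theta\to0$, then $m$ is bounded independently of the solution, and Theorem \ref{thm2} is unconditional. For constant $\kappa$ it gives convergence provided that $\nu/\inf\theta^\nu\to0$. We do not know how to remove this proviso, which is absent from Theorem \ref{thm1}. Shocks of large amplitude are not treated.
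\end{remark}

\section{Ideas of the proof}
By scaling we take $\nu=1$. The perturbation is then arbitrarily large.

\subsection{Where the flow must be controlled}
The method of $a$-contraction with shifts \cite{KV16,KV21} follows the integral of $a(x-X)H(U|\tilde U(x-X))$, where $\tilde U$ is the viscous shock and $a$ is a weight. Its derivative contains fluxes such as $pu$ and $\theta_x/v$, which the entropy and its dissipation do not control. In \cite{EEK} they are handled by the diffusion of $v$, which \eqref{NSF} lacks. However, these fluxes appear only where the weight or the profile varies. We make both constant outside a bounded window, and we keep the window where the flow is regular.

\subsection{An $\e$-regularity theorem}
Proposition \ref{propR} provides such places. If the relative entropy is small on one interval at one time, and the entropy production nearby is small, then the density and $\|\theta\|_{L^2}$ are locally bounded. Nothing is assumed about the surrounding flow, so a cut-off function cannot be used at first. We work instead on intervals whose endpoints minimize a primitive of the energy. At these endpoints $u$ and $\theta$ are automatically bounded, and the area formula controls the fluxes there.

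\subsection{A shift that jumps}
When the window meets an irregular region, we move it upstream at once. If the region carries relative entropy, the move lowers its weight, and the functional decreases. Otherwise the region produces entropy, and a small part of this production pays for the move.

\subsection{The tails of the profile}
Truncating the profile at a fixed radius would cause an error linear in time. We truncate it at essentially the largest radius $r$ at which the flow is regular. The error is then $e^{-c\e r}$, while an obstruction at distance $r$ forces a dissipation of at least $r^{-6}$.

\section{Preliminaries}
From now on $\nu=1$. Put
\[
\Sigma=\mu\frac{u_x}v,\qquad S=\Sigma-p,\qquad Q=\kappa\frac{\theta_x}v,\qquad d=\frac{\mu u_x^2}{v\theta}+\frac{\kappa\theta_x^2}{v\theta^2}.
\]
Then
\begin{equation}\label{sys}
v_t=u_x,\quad u_t=S_x,\quad \Big(c_v\theta+\frac{u^2}2\Big)_t=(Su+Q)_x,\quad s_t=\Big(\frac Q\theta\Big)_x+d .
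\end{equation}
Since $\Sigma^2\le\mu dp/R$ and $p=\Sigma-S$, we have
\begin{equation}\label{pS}
|\Sigma|\le C\sqrt{dp},\qquad p\le Cd-2S .
\end{equation}
For every measurable $I\subset\RR$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{sob}
\int_I\frac{\sqrt\kappa\,|\theta_x|}{\theta}\le\Big(\int_Iv\int_Id\Big)^{1/2},\qquad \int_I|u_x|\le C\Big(\int_Iv\theta\int_Id\Big)^{1/2}.
\end{equation}

\subsection{Relative quantities}
We write $(\varphi,\psi,\zeta)=U-V$ and $H=H(U|V)$. A tilde marks quantities evaluated at $V$. Note that
\begin{equation}\label{H2}
H=\tfrac12\psi^2+c_v\zeta+\pt\varphi-\tht(s-\st).
\end{equation}
For $V,V'$ in a compact set of states and arbitrary $U$, \eqref{H} and \eqref{H2} give
\begin{equation}\label{change}
\begin{gathered}
|\varphi|+|\psi|+|\zeta|+|s-\st|\le C(\sqrt H+H),\\
|H(U|V')-H|\le C|V-V'|(\sqrt H+H)+C|V-V'|^2 .
\end{gathered}
\end{equation}
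We regard $p$ and $\theta$ as functions of $(v,s)$, so that $\theta_v=-p_s$. We set
\[
p(U|V)=p-\pt-\pt_v\varphi-\pt_s(s-\st),
\]
and define $\theta(U|V)$ in the same way. Since $p$ is the exponential of a convex function of $(v,s)$, we have $p(U|V)\ge0$.

\begin{lemma}\label{lemid}
Let $J(U|V)=(p-\pt-\Sigma)\psi-Q\zeta/\theta$. For any $V\in H^1_{loc}$ with values in a compact set of states,
\begin{multline}\label{id}
H_t+J_x=-\tht d+\ut_x\Sigma+\tht_x\frac Q\theta\\
-\ut_x(p-\pt)-(\ut_t+\pt_x)\psi+\pt_t\varphi-\tht_t(s-\st).
\end{multline}
If $\vt_t=\ut_x$, the second line equals
\begin{equation}\label{id2}
-\ut_x\,p(U|V)-(\ut_t+\pt_x)\psi-\st_t\big(\zeta-\theta(U|V)\big).
\end{equation}
\end{lemma}
\begin{proof}
Differentiate \eqref{H2} in time. By \eqref{sys}, the derivatives of $U$ contribute $-J_x+\ut_x(S+\pt)-\pt_x\psi+\tht_xQ/\theta-\tht d$. By the Gibbs relation, those of $V$ contribute $-\ut_t\psi+\pt_t\varphi-\tht_t(s-\st)$. For \eqref{id2}, expand $\pt_t$ and $\tht_t$ by the chain rule and use $\theta_v=-p_s$.
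\end{proof}

\subsection{Two lemmas on the stress}
Until the end of Section \ref{secC} we fix a state $U_+$. By Galilean invariance we take $u_+=0$. Constants $c,C>0$ depend only on $U_+,R,\gamma,\mu,\kappa$, unless a subscript indicates otherwise. We write
\[
K(U|V)=\tfrac12\psi^2+c_v\tht\,\Phi(\theta/\tht),\qquad K=K(U|U_+),\qquad H_+=H(U|U_+).
\]
Given a time $t_0$, we use the stress potential of Kazhikhov and Shelukhin \cite{KS}:
\begin{equation}\label{B}
B(t,x)=\int_{t_0}^tS(t',x)\,dt',\qquad B_x=u(t)-u(t_0).
\end{equation}
By \eqref{pS}, a bound on $B$ at one point $(t,x)$ controls the time integral of $p$ along the particle $x$.

\begin{lemma}\label{lemB}
There is $\delta_0>0$ such that the following holds. Let $I$ be an interval of length $\Lambda\ge1/4$, and let $|t_1-t_0|\le8\Lambda$. If $\int_IH_+(t_0)\le\delta_0\Lambda$, and $\int_IK\le\delta_0\Lambda$ at all times between $t_0$ and $t_1$, then $|B(t_1,\cdot)|\le C\Lambda$ on $I$.
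\end{lemma}
\begin{proof}
Take $0\le\chi\in C_c^\infty(I)$ with $\int\chi=1$ and $\Lambda\chi+\Lambda^2|\chi'|\le C$. Let $M=\int\chi v$ and $N=\int\chi vB$. We have $|M(t_0)-v_+|\le C\sqrt{\delta_0}$ and $|M'|=|\int\chi'u|\le C\sqrt{\delta_0}/\Lambda$. Hence $M\ge v_+/2$. By \eqref{B} the oscillation of $B$ on $I$ is at most $C\Lambda$, so $\sup_I|B|\le C(|N|+\Lambda)$. Since $vS=\mu u_x-R\theta$,
\[
N'=-\int u\big(\chi'B+\chi(u-u(t_0))\big)-\int(\mu\chi'u+R\chi\theta).
\]
Thus $|N'|\le C(|N|/\Lambda+1)$, and Gronwall's inequality applies.
\end{proof}

\begin{lemma}\label{lemV}
Let $\phi(t),\chi(x)\ge0$ be test functions of integral one. Consider a sequence of solutions such that $K+d\to0$ in $L^1$ on a rectangle containing the support of $\phi\chi$, and $\iint\phi\chi S\to-p_+$. Then $\iint\phi\chi H_+\to0$.
\end{lemma}
\begin{proof}
By \eqref{pS}, $\iint\phi\chi p$ is bounded and $\iint\phi\chi|\Sigma|\to0$. Hence $\iint\phi\chi p\to p_+$, and $\iint\phi\chi|S|$ is bounded. The function $M(t)=\int\chi v$ equals $M_0+o(1)$ with $M_0$ independent of $t$.

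Let $g=\int_{-\infty}^x\chi(v-M)$. It has compact support in $x$, and $|g|\le2M$, $|g_t|\le C(|u|+\int|u|)$. The momentum equation gives
\[
\iint\phi\chi(v-M)S=\iint(\phi g)_tu=o(1)(1+M_0).
\]
Also $\iint\phi\chi vS=-\iint\phi(\mu\chi'u+R\chi\theta)\to-R\theta_+$. Therefore $M_0\to R\theta_+/p_+=v_+$. It remains to integrate against $\phi\chi$ the inequality
\[
\Phi(v/v_+)\le(v/v_+-1)+(p/p_+-1)-\log(\theta/\theta_+).\qedhere
\]
\end{proof}

\section{The weighted estimate for a single shock}
We consider a $3$-shock $\bar U$ with upstream state $U_+$, so that $u_-=\e$. To be able to combine it with other waves, we work on a half-line.

\begin{theorem}\label{thm3}
Let $\e$ be small enough, depending on $U_+$. Let $T\ge1$ and $\ell\ge0$, and let $U\in\Xc_T$ solve \eqref{sys} with right end state $U_+$. Put
\[
\Ec_1=1+\ell+\int_0^\infty H_+(0,x)\,dx,\qquad \Psi(t)=\int_0^tJ(U|U_-)(t',\ell)\,dt' .
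\]
Then there are $X\in BV(0,T)$ with $X>\ell$, and bounded functions $F,\Pi\ge0$ with $\Pi$ nondecreasing, such that for all $t\in[0,T]$
\begin{gather}
F(t)+\Pi(t)\le\Psi(t)+C_\e\Ec_1+\tfrac1{10}\big(\sup F+\Pi(T)\big),\label{hl1}\\
\int_\ell^\infty H\big(U(t,x)|\bar U(x-X(t))\big)dx\le C_\e(F(t)+1),\label{hl2}\\
|X(t)-\sigma t|\le C_\e\big(\Ec_1+\Pi(T)+\sqrt{t\,\Pi(T)}\big).\label{hl3}
\end{gather}
\end{theorem}

\subsection{Properties of small shock waves}
Let $n_1=\mu/v$ and $n_2=\kappa/(v\theta)$, with values $n_i^+$ at $U_+$. Set
\[
\sigma_*=\sqrt{\frac{\gamma p_+}{v_+}},\quad A=\frac{p_{vv}(U_+)}{2\sigma_*^2}=\frac{\gamma+1}{2v_+},\quad b=\frac{(\gamma-1)\theta_+}{\sigma_*v_+},\quad n_*=n_1^++b^2n_2^+ .
\]
Then $\sigma=\sigma_*+O(\e)$. The next lemma is standard (see \cite{G,KVWNSF,MP}). We recall the argument because we need the constant in \eqref{prof}.

\begin{lemma}\label{lemprof}
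For small $\e$ there is a traveling wave $\tilde U(x-\sigma t)$ of \eqref{sys} from $U_-$ to $U_+$. The function $k=1-\ut/\e$ increases from $0$ to $1$, we may take $k(0)=1/2$, and
\begin{equation}\label{prof}
k'=\frac{A\e}{n_*}(1+O(\e))\,k(1-k),\quad \vt'=-\frac{\ut'}\sigma,\quad \tht'=(b+O(\e))\ut' .
\end{equation}
Moreover $\st'=O(\e)\ut'$, and $|\tilde U-\bar U|+|\tilde U'|+|\tilde U''|\le C\e e^{-c\e|\xi|}$.
\end{lemma}
\begin{proof}
The integrated profile equations are $\vt=v_+-\ut/\sigma$ and
\[
\tilde\Sigma=\pt-p_+-\sigma\ut,\qquad \tilde Q=p_+\ut+\tfrac12\sigma\ut^2-\sigma c_v(\tht-\theta_+).
\]
For $\sigma=\sigma_*$, the linearization of this planar system at $(0,\theta_+)$ has kernel spanned by $(1,b)$ and one negative eigenvalue. For $\sigma$ near $\sigma_*$, the center manifold is a curve of slope $b+O(\e)$ through both rest points. On it $\ut'=g\,\ut(\ut-\e)$, where $g$ is a $C^1$ function of $(\ut,\e)$.

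For $0\le\ut\le\e$ the second equation gives $\tilde Q=-\sigma\theta_+(\st-s_+)+O(\e^3)$. Since $p_s(U_+)=\sigma_*b$, the first becomes
\[
n_*\ut'=p(\vt,s_+)-p_+-\sigma\ut+O(\e^3)=A\ut(\ut-\e)+O(\e^3).
\]
Taking $\ut=\e/2$ shows that $g(0,0)=A/n_*$. All the assertions follow.
\end{proof}

\subsection{Construction of the weight and the shift}
Put
\[
\lambda=\e^{1/4},\qquad r_0=\e^{-1}|\log\e|^2,\qquad L_1=2+2\sigma_*,\qquad L=2L_1+10 .
\]
Let $f$ be smooth, with $f(-\infty)=0$ and $0\le f'\le\e^{3/2}$. We require that $f'=\e^{3/2}$ for $|\xi|\le r_0-1$ and $f'=0$ for $|\xi|\ge r_0$.

For $r\ge r_0$ let $\chi_r(\xi)=\chi_0(|\xi|-r)$, where $\chi_0$ is smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
\[
V_r=\chi_r\tilde U+(1-\chi_r)\bar U,\quad k_r=\chi_rk+(1-\chi_r)\mathbf 1_{\{\xi>0\}},\quad a_r=1+\lambda k_r+f .
\]
Then
\begin{equation}\label{aV}
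1\le a_r\le1+2\lambda,\qquad 0\le a_r'\le C\lambda\e,\qquad |V_r'|\le C\e k_r'\le C\frac\e\lambda a_r' .
\end{equation}
With $a=a_r(x-X)$ and $V=V_r(x-X)$, we set
\begin{gather*}
F_r(t,X)=\int_\ell^\infty aH(U|V)\,dx,\qquad E=\int a'H\,dx,\\
Y=-\partial_XF_r=E+\int a\big(-\ut'\psi+\pt'\varphi-\tht'(s-\st)\big)dx .
\end{gather*}
We always have $X-r-2>\ell$. By \eqref{change} and \eqref{aV}, for \emph{every} $U$,
\begin{equation}\label{Ylow}
|Y-E|\le C\e\sqrt{E/\lambda}+C\frac\e\lambda E\le\frac E2+C\frac{\e^2}\lambda .
\end{equation}
Between its jumps the shift will solve
\begin{equation}\label{ODE}
\dot X=\sigma+\omega,\qquad \omega=\frac\sigma2\max\big(-1,\min(1,Y/\e^2)\big).
\end{equation}
The right-hand side is continuous in $t$ and Lipschitz in $X$. Note that $\sigma/2\le\dot X\le2\sigma_*$ and $\omega Y\ge c\e^2\omega^2$.

\subsection{Main propositions}
Given $C_*,\delta>0$, we call $U$ \emph{tame} on an interval $W$ at a given time if, for every unit interval $I\subset W$,
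\[
\inf_Iv\ge\frac1{C_*},\qquad \int_I(\theta^2+u^4)\le C_*,\qquad \int_IH_+\le\delta .
\]
No upper bound on $v$ is required.

\begin{proposition}\label{propR}
There is $C_*$ such that for every $\delta>0$ there is $\eta\in(0,1)$ with the following property. Let $\mathcal J=[t_a,t_b]$ have length between $1$ and $2$, and let $t_0\in\mathcal J$. If a solution satisfies
\begin{equation}\label{good}
\int_{-1}^1H_+(t_0,x)\,dx\le\eta,\qquad \int_{\mathcal J}\int_{|x|\le1/\eta}d\,dx\,dt\le\eta,
\end{equation}
then $\int_{-L}^LH_+\le\delta$ for all $t\in\mathcal J$, and $U$ is tame on $[-L,L]$ for all $t\in[t_a+1,t_b]$.
\end{proposition}

\begin{proposition}\label{propC}
Let $C_*$ be as above, and let $\delta$ and $\e$ be small enough. Let $r\ge r_0$. Suppose that $X$ solves \eqref{ODE} on a time interval during which $U$ is tame on $W=[X-r-2,X+r+2]\subset(\ell,\infty)$. Then there is an integrable function $\Pc\ge\omega Y$ such that, at almost every time,
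\begin{gather}
\frac d{dt}F_r(t,X(t))\le\Psi'-c\Pc+e^{-c\e r},\label{Ca}\\
\int_Id\le C\Pc+C\e^4|I|\qquad\text{for all measurable }I\subset(\ell,\infty),\label{Cb}\\
\int_WK(U|V)+\int_{|x-X|\le L}H(U|V)\le Cr^3\Pc .\label{Cc}
\end{gather}
\end{proposition}

They are proved in Sections \ref{secR} and \ref{secC}.

\subsection{Proof of Theorem \ref{thm3} from Propositions \ref{propR} and \ref{propC}}
We fix a small $\delta\le\delta_0$ as in Proposition \ref{propC}, and then $\eta$ as in Proposition \ref{propR}. Here $o(1)$ tends to zero with $\e$, uniformly in $U,T,\ell$. An integer $j$ is \emph{good} for $(t_0,\mathcal J)$ if \eqref{good} holds with the origin moved to $j$.

\step{1: The initial layer}
On $[0,1]$ put $\Pc=\int_\ell^\infty d$. Let $j_0$ be the first integer larger than $\ell+r_0+L+1/\eta$ that is good for $(0,[0,1])$. Counting the integers that are not good gives
\begin{equation}\label{j0}
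j_0\le r_0+C_\eta\Big(\Ec_1+\int_0^1\Pc\Big).
\end{equation}
Let $I=[j_0,j_0+1]$. By Proposition \ref{propR} and Lemma \ref{lemB}, $\int_IH_+\le\delta$ and $\sup_I|B|\le C$ for $t\le1$.

Take $0\le\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $v_+$, and set
\[
z(t,x)=\int_{j_0}^x\chi(v)\Big/\int_I\chi(v).
\]
The denominator is at least $1/2$. Let $V=U_-$ to the left of $I$ and $V=U_+$ to its right. On $I$, interpolate $\ut$ and $\pt$ affinely in $x$, and $\tht$ affinely in $z$. Then
\[
|\tht_xQ/\theta|\le C\sqrt d,\qquad |\tht_t|\le C\int_I|\chi'(v)u_x|\le C\Big(\int_Id\Big)^{1/2},\qquad \int_0^t\ut_xS\,dt'=\ut_xB .
\]
For $t<1$ put $F=\int_\ell^\infty H(U|V)$ and $X=j_0$. By \eqref{id}, \eqref{change} and \eqref{j0},
\begin{equation}\label{start}
F(t)+c\int_0^t\Pc\le\Psi(t)+C\Ec_1+C\e^2j_0\le\Psi(t)+C_\e\Ec_1+o(1)\int_0^1\Pc .
\end{equation}
At $t=1$ we replace this functional by $F_{r_0}(1,j_0)$. By \eqref{change} and \eqref{aV}, the increase is at most $o(1)\sup F+C_\e$.

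\step{2: Construction of $X$}
Let $1\le n<T$ be an integer, and put $\mathcal J_n=[n-1,n+1]\cap[0,T]$. Call a position $X$ \emph{admissible} if every integer $j$ with $|j-X|\le r_0-3$ is good for $(n,\mathcal J_n)$. All large $X$ are admissible. Let $N_n\ge0$ be the least integer for which
\[
X_n=X(n-)+N_n
\]
is admissible.

Let $r_n$ be the largest $r\in[r_0,\,r_0+\sigma(n-1)/2]$ such that $U$ is tame on $[X_n-r-L_1,X_n+r+L_1]$ at all times in $[n,n+1]\cap[0,T]$. By Proposition \ref{propR}, $r=r_0$ has this property. On this time step we solve \eqref{ODE} with $r=r_n$ and $X(n)=X_n$, and we put $F=F_{r_n}(t,X(t))$.

Since $X_n-r_n\ge j_0-r_0>\ell+L+1/\eta$, all the sets used here and below lie in $(\ell,\infty)$. Proposition \ref{propC} applies on every step and defines $\Pc$ on $[1,T]$.

\step{3: The cost of a jump}
Changing the radius from $r$ to $r'$ at a fixed center changes the integrand by at most $Ce^{-c\e|x-X|}(1+H_+)$, and only inside the larger window. If that window is tame, the cost is at most $e^{-c\e\min(r,r')}$. Here and below we absorb powers of $\e$ by decreasing $c$, which is possible because $\e r\ge|\log\e|^2$.

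If $N_n=0$, this is the only change at time $n$. If $N_n\ge1$, we reduce the radius to $r_0$, move the center by $N_n$ unit steps, and enlarge the radius to $r_n$. Each unit move starts from an inadmissible position.

Suppose that some $j$ near that position violates the first condition in \eqref{good}. Then $f'=\e^{3/2}$ on $[j-1,j+1]$ throughout the move, so $E\ge c\eta\e^{3/2}$. Since $\e^2/\lambda=\e^{7/4}$, \eqref{Ylow} gives $Y\ge c\eta\e^{3/2}$. During any other move we still have $Y\ge-C\e^{7/4}$.

We count these other moves. Let $M$ be the number of relevant integers that violate the second condition in \eqref{good}. Their intervals $|x-j|\le1/\eta$ overlap at most $C/\eta$ times. By \eqref{Cb},
\[
M\eta\le\frac C\eta\Big(\int_{\mathcal J_n}\Pc+\e^4\frac M\eta\Big),\qquad\text{so}\qquad M\le C_\eta\int_{\mathcal J_n}\Pc .
\]
Each such integer accounts for at most $2r_0$ moves. Now $\e^{3/2}r_0=o(1)$ and $e^{-c\e r_0}=o(\e^{3/2})$. In all cases we obtain
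\begin{equation}\label{jump}
F(n)-F(n-)\le-c\eta\e^{3/2}N_n+o(1)\int_{\mathcal J_n}\Pc+e^{-c\e r_{n-1}}+e^{-c\e r_n}.
\end{equation}
For $n=1$, $F(1-)$ here stands for $F_{r_0}(1,j_0)$.

\step{4: The cost of the truncation}
We claim that, for small $\e$,
\begin{equation}\label{tail}
\int_{\mathcal J_n}\Pc\ge r_n^{-6}\qquad\text{if }n+1\le T\text{ and }r_n<r_0+\sigma(n-1)/2 .
\end{equation}
Suppose that this fails along a sequence $\e\to0$. Write $r=r_n$ and $x_\pm=X_n\pm(r-L_1)$. Let $\phi$ be a translate of a fixed test function, supported in $(n,n+1)$. Let $\chi$ be supported in $(-2,2)$ and positive on $[-1,1]$. Both are nonnegative with integral one.

The intervals of radius $2$ about $X_n$ and $x_\pm$ lie in $W$ during the step. By \eqref{Cb} and \eqref{Cc}, $K+d\to0$ in $L^1$ on the three corresponding rectangles, and $H_+\to0$ in $L^1$ on the central one. Since $v\ge1/C_*$, it follows that
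\[
\iint\phi(t)\chi(x-X_n)S\to-p_+ .
\]
For any $x,x'$ in these intervals,
\[
\int\phi\,\big(S(t,x)-S(t,x')\big)dt=-\int\phi'\int_{x'}^x(\psi+\ut).
\]
By \eqref{Cc}, the contribution of $\psi$ is at most $C(r\cdot r^3\cdot r^{-6})^{1/2}\to0$. That of $\ut$ is $O(\e)$, because $|\frac d{dt}\int_{x'}^x\ut|\le C\e$. Hence $\iint\phi(t)\chi(x-x_\pm)S\to-p_+$.

By Lemma \ref{lemV}, the first condition in \eqref{good} holds around each of $x_\pm$ at some time in $(n,n+1)$. By \eqref{Cb}, the second holds there with $\mathcal J=\mathcal J_n$. Proposition \ref{propR} then shows that $U$ is tame on $[x_\pm-L,x_\pm+L]$ throughout $[n,n+1]$. This contradicts the maximality of $r_n$ and proves \eqref{tail}.

Since $\sup_{r\ge r_0}r^6e^{-c\e r}=o(1)$, we conclude that
\begin{equation}\label{sumerr}
\sum_ne^{-c\e r_n}\le C_\e+o(1)\int_0^T\Pc .
\end{equation}
The constant $C_\e$ covers the last step and those on which $r_n=r_0+\sigma(n-1)/2$.

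\step{5: Conclusion}
Put $\Pi(t)=c\int_0^t\Pc+c\eta\e^{3/2}\sum_{n\le t}N_n$. Adding \eqref{start}, \eqref{Ca} and \eqref{jump}, and using \eqref{sumerr}, we obtain \eqref{hl1}. Inequality \eqref{hl2} follows from \eqref{change}. Finally,
\[
|X(t)-\sigma t|\le j_0+\sigma+\sum_nN_n+\int_1^{\max(1,t)}|\omega|,
\]
and $\e^2\omega^2\le C\Pc$. Together with \eqref{j0}, this gives \eqref{hl3}.\qed

\section{Proof of Proposition \ref{propR}}\label{secR}
\subsection{An energy inequality with free endpoints}
For $\beta\in\RR$ put
\[
K_\beta=K+\beta u+\tfrac12\beta^2,\qquad j_\beta=S(u+\beta)+Q(1-\theta_+/\theta).
\]
Thus $K_\beta$ is $K$ with $u+\beta$ in place of $u$. By \eqref{sys},
\begin{equation}\label{Keq}
\partial_tK_\beta=\partial_xj_\beta-\theta_+d+R\theta_+\Sigma/\mu .
\end{equation}
For $0<h\le1$, $\Lambda>0$ and $\alpha\in[h/2,h]$, define
\[
q_\alpha(t)=\min_{0\le y\le\Lambda}\int_0^y\Big(K_\beta(t,x)+\frac{2hx}\Lambda-\alpha\Big)dx,\qquad q=\frac2h\int_{h/2}^hq_\alpha\,d\alpha .
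\]
Let $\Gamma_t$ be the compact set of all minimizers, for all these $\alpha$, and let $\bar y(t)=\max\Gamma_t$. The function $\bar y$ is upper semicontinuous, and
\begin{equation}\label{qb}
\bar y\le\Lambda/2,\qquad -h\Lambda\le q\le0,\qquad \int_0^{\bar y}K_\beta\le h\Lambda .
\end{equation}

\begin{lemma}\label{lemT}
The function $q$ is absolutely continuous. If $0\notin\Gamma_t$, then $K_\beta\le h$ on $\Gamma_t$. For almost every such $t$,
\begin{equation}\label{touch}
|q'(t)+j_\beta(t,0)|\le C_{h,\Lambda}\int_0^{\bar y(t)}\big(d+\sqrt{dp}\big)dx+\frac4\Lambda\int_{\Gamma_t}p\,|u+\beta|\,dx .
\end{equation}
\end{lemma}
\begin{proof}
The primitive of $K_\beta$ is absolutely continuous in time with values in $H^1(0,\Lambda)$. So it is differentiable in the uniform norm for almost every $t$. Fix such a $t$. Minimizers depend monotonically on $\alpha$, so the minimizer $y_\alpha$ is unique except for countably many $\alpha$. When it is unique, \eqref{Keq} gives
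\[
q_\alpha'=j_\beta(t,y_\alpha)-j_\beta(t,0)+\int_0^{y_\alpha}(-\theta_+d+R\theta_+\Sigma/\mu).
\]
The last integral is bounded by \eqref{pS}.

Let $g=K_\beta+2hx/\Lambda$. All minimizers are interior, so $g(y_\alpha)=\alpha$. Hence $K_\beta\le h$ on $\Gamma_t$, and by the area formula
\[
\int_{h/2}^h|j_\beta(t,y_\alpha)|\,d\alpha\le\int_{\Gamma_t}|j_\beta||g_x|\,dx .
\]
On $\Gamma_t$ the quantities $|u+\beta|$, $\theta$ and $1/\theta$ are bounded. There we have $|j_\beta|\le p|u+\beta|+C\sqrt{dp}$ and $|g_x|\le C\sqrt{d/p}+2h/\Lambda$. Multiplying these bounds gives \eqref{touch}.
\end{proof}

When $\beta=0$, we have
\[
q_\alpha+\frac{\alpha^2\Lambda}{4h}=\min_y\Big[\int_0^yK+\frac h\Lambda\Big(y-\frac{\alpha\Lambda}{2h}\Big)^2\Big].
\]
Let $\Delta(t)$ be the average of this quantity over $\alpha$, so that $\Delta'=q'$. The quantity is nonnegative and $\Lambda$-Lipschitz in $\alpha$. It is therefore uniformly small when its average is small. Consequently $\Delta\le\int_0^{\Lambda/2}K$, and for an absolute constant $c_0>0$,
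\begin{equation}\label{def}
\Delta\le c_0h\Lambda\quad\Longrightarrow\quad\Gamma_t\subset[\Lambda/5,\Lambda/2]\ \text{ and }\ \int_0^{\Lambda/5}K\le\Delta .
\end{equation}
The same construction on $[-\Lambda,0]$ gives a function $\Delta_-$. In the inequality for $(\Delta+\Delta_-)'$ the two terms $j_0(t,0)$ cancel.

\subsection{Propagation of smallness}
We argue by contradiction. Take a sequence of solutions satisfying \eqref{good} with $\eta\to0$. It suffices to prove the conclusions of the proposition along a subsequence, with $C_*$ depending only on the gas and $U_+$. We omit the index of the sequence, and $o(1)$ refers to its limit.

\step{1: Propagation in time}
Take $t_0=0$. We show that there is a fixed $\tau>0$ such that, uniformly for $t\in\mathcal J'=\mathcal J\cap[-\tau,\tau]$,
\begin{equation}\label{st1}
\int_{|x|\le1/20}H_+\to0,\qquad \int_0^tj_0(t',0)\,dt'\to0,\qquad B(t,0)+p_+t\to0 .
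\end{equation}
We treat $t\ge0$. The argument for $t\le0$ is the same, since \eqref{touch} and Lemma \ref{lemB} hold in both time directions.

Use $\beta=0$ and $h=\Lambda=1$. Let $[0,t_*]\subset\mathcal J$ be the maximal interval on which $\Delta+\Delta_-\le c_1$, where $c_1=\min(c_0,\delta_0/3)$. By \eqref{def} and Lemma \ref{lemB}, $|B(t,0)|\le C$ on this interval.

For $x>0$, let $t(x)$ be the last time in $[0,t_*]$ at which $\bar y\ge x$, if there is one. By \eqref{qb} and \eqref{B}, $|B(t(x),x)|\le C$. Hence \eqref{pS} gives
\begin{equation}\label{part}
\int_0^{t(x)}p(t,x)\,dt\le C+C\int_{\mathcal J}d(t,x)\,dt .
\end{equation}
Do the same for $x<0$, and let $\Omega=\{0\le t\le t(x)\}$. Then $\iint_\Omega\sqrt{dp}\to0$. Since $\mu(\log v)_t=\Sigma$,
\begin{equation}\label{logv}
\int\sup_{t\le t(x)}|\log(v/v_+)|\,dx\to0 .
\end{equation}
So $v\to v_+$ uniformly on $\Omega$, apart from a set of particles of measure $o(1)$. By \eqref{part}, these particles contribute $o(1)$ to $\iint_\Omega p$. For the other particles $p\le C$ on $\Gamma_t$. Thus \eqref{touch} yields $\Delta+\Delta_-\le Ct+o(1)$. For a fixed small $\tau$, therefore, all these estimates hold on $\mathcal J'\times[-1/5,1/5]$, and $\int_{-1/5}^{1/5}K\le c_1$ on $\mathcal J'$.

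We now improve boundedness to convergence. Let $I=[-1/6,1/6]$. Testing $v_t=u_x$ gives $\int_Iv\le C$. Outside a set of times of measure $o(1)$ we have $\int_Id=o(1)$. At these times, by \eqref{sob}, $\theta$ is bounded on $I$, and the oscillations of $\theta$ and $u$ on $I$ tend to zero. Together with \eqref{part} and \eqref{logv}, this shows that $S$ differs from a function of $t$ alone by $o(1)$ in $L^1(\mathcal J'\times I)$. Hence $\int\chi u\to0$ uniformly in $t$ for every $\chi\in C_c^\infty(I)$. It follows that $u\to0$ in measure on $\mathcal J'\times I$.

Apply Lemma \ref{lemT} again, now with $h=1$ and $\Lambda=1/3$. Then $\Gamma_t\subset I$, and the time integral of the whole right-hand side of \eqref{touch} tends to zero. By \eqref{def} and continuity in time, $\Delta+\Delta_-\to0$ uniformly. So $\int_{|x|\le1/15}K\to0$ uniformly, and the one-sided inequality \eqref{touch} gives the second limit in \eqref{st1}.

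Moreover $S\to-p_+$ in $L^1$ on $\mathcal J'\times[-1/15,1/15]$, which with \eqref{B} gives the third limit. Finally, $\int\chi(v-v_+)\to0$ uniformly for test functions $\chi$ on this interval. With \eqref{logv} this gives the first.

\step{2: Propagation in space}
Let $[t_1,t_2]$ be a fixed nondegenerate interval contained in all the $\mathcal J'$. We show that
\begin{equation}\label{st2}
H_+\to0\quad\text{in }L^1_{loc}\big((t_1,t_2)\times\RR\big).
\end{equation}
Fix a closed subinterval of length $\tau'>0$, a large $\Lambda$, and a small $\beta>0$. Use Lemma \ref{lemT} with $h=2\beta^2$. By \eqref{st1} we eventually have $q_\alpha<0$, so that $0\notin\Gamma_t$. Also $\int j_\beta(t,0)\,dt=-\beta p_+\tau'+o(1)$ on the subinterval.

Let $y^*$ be the maximum of $\bar y$ on the subinterval, and let $0<x\le y^*$. At the first and last times at which $\bar y\ge x$, \eqref{qb} gives $\int_0^x|u|\le C\beta\Lambda$. Between these times, by \eqref{pS}, \eqref{B} and \eqref{st1},
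\[
\int p(t,x)\,dt\le C(\tau'+\beta\Lambda)+C\int_{\mathcal J}d(t,x)\,dt+o(1).
\]
Since $|u+\beta|\le2\beta$ on $\Gamma_t$, integration of \eqref{touch} gives
\[
\beta p_+\tau'\le2\beta^2\Lambda+C\beta\frac{y^*}\Lambda(\tau'+\beta\Lambda)+o(1).
\]
If $\beta\Lambda/\tau'$ is small, it follows that $y^*\ge c\Lambda$. At some time of the subinterval we then have $\int_0^{c\Lambda}K\le C\beta^2\Lambda$. The subinterval and $\Lambda$ are arbitrary, and $\beta$ is arbitrarily small. By a diagonal argument, every $t\in(t_1,t_2)$ is a limit of times at which $K\to0$ in $L^1_{loc}([0,\infty))$.

Applying \eqref{pS} and \eqref{B} between such times gives, for $t_1<t'<t''<t_2$,
\[
\limsup\int_{t'}^{t''}\!\!\int_0^\Lambda p\le2p_+\Lambda(t''-t').
\]
Now use Lemma \ref{lemT} with $\beta=0$ and $h=1$. Again $0\notin\Gamma_t$ by \eqref{st1}. The oscillation of $\Delta$ on $[t',t'']$ is at most $C(t''-t')+o(1)$, and $\Delta\to0$ at the times just found. So $\Delta\to0$ locally uniformly.

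By \eqref{def} and symmetry, $K\to0$ in $L^1_{loc}(\RR)$, locally uniformly in $t$. By \eqref{B} and \eqref{st1}, $S\to-p_+$ in distributions. Lemma \ref{lemV} gives \eqref{st2}.

\step{3: Iteration}
After a translation and passage to a subsequence, $\mathcal J=[0,t_b]$, and both $t_b$ and $t_0$ converge. Consider the points of the limiting interval that are limits of times at which $H_+\to0$ in $L^1_{loc}(\RR)$. By Steps 1 and 2, these include all points within $\tau$ of $\lim t_0$, and all points within $\tau$ of any such point. So they fill the interval. Applying Step 1 at finitely many times and positions, we obtain
\begin{equation}\label{st3}
\sup_{t\in\mathcal J}\int_{|x|\le L+1}H_+\to0 .
\end{equation}

\subsection{Smoothing}
Let $I\subset[-L,L]$ be a unit interval, and let $I'$ be the concentric interval of length $3$. Define $B$ with base time $0$. By \eqref{st3} and Lemma \ref{lemB}, $|B|\le C$ on $\mathcal J\times I'$. By \eqref{sob}, $\theta\ge\theta_+/2$ on $I'$ outside a set of times of measure $o(1)$. The identity
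\[
\mu\big(ve^{-B/\mu}\big)_t=R\theta e^{-B/\mu}
\]
of \cite{KS} now gives $v\ge c$ on $I'$ for $t\ge1/2$.

For these times we localize another estimate of \cite{KS}. Let $g(\theta)$ be smooth and convex, with $g=0$ for $\theta\le1$ and $g'=c_v$ for $\theta\ge2$. Put $z=g(\theta)+u^2/2$. Since $-Su_x\le C\theta^2/v$,
\[
z_t\le\Big(\frac{g'}{c_v}Q+uS\Big)_x-\Big(1-\frac{g'}{c_v}\Big)Su_x\le\Big(\frac{g'}{c_v}Q+uS\Big)_x+C .
\]
By \eqref{kappa} and Young's inequality,
\begin{gather*}
z_x\Big(\frac{g'}{c_v}Q+uS\Big)\ge c\frac{|g(\theta)_x|^2}v-C\frac{u^2u_x^2}v-Cu^2\theta^2,\\
(u^4)_t\le4(u^3S)_x-c\frac{u^2u_x^2}v+Cu^2\theta^2 .
\end{gather*}
Take $\chi\in C_c^\infty(I')$ with $0\le\chi\le1$ and $\chi=1$ on $I$. For a large constant $C_1$, put
\[
y=\int\chi^4(z^2+C_1u^4),\qquad \mathcal D=\int\chi^4\frac{|g(\theta)_x|^2+u^2u_x^2}v,\qquad M=\|\chi^2z\|_\infty .
\]
We have $\theta\le C(1+z)$ and $\int_{I'}(z+v)\le C$. The preceding inequalities give
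\begin{align*}
y'+c\mathcal D&\le C\int\big(\chi^4u^2\theta^2+\chi^2z^2+\chi^3z|u|\theta+\chi^4z\big)\\
&\le CM^2\int_{I'}u^2+C(1+M^{3/2}).
\end{align*}
Also $M\le\int|(\chi^2z)_x|\le C(1+\sqrt{\mathcal D})$ and $y\le CM$. Since $\int_{I'}u^2=o(1)$, we get $y'+cy^2\le C$. Hence $y\le C$ for $t\ge1$, whatever the value of $y(1/2)$. The constants do not depend on $\delta$, and the proposition is proved.\qed

\section{Proof of Proposition \ref{propC}}\label{secC}
In this section $o(1)$ tends to zero with $\delta+\e$. We write $\xi=x-X$, and $\mathfrak e$ denotes a quantity bounded by $e^{-c\e r}$.

\subsection{A nonlinear Poincar\'e inequality}
We use the following result of Kang and Vasseur.

\begin{lemma}[{\cite[Proposition 3.3]{KV21}}]\label{lemKV}
For every $C_1>0$ there is $\delta_2>0$ such that, if $\int_0^1\mathcal W^2\le C_1$ and $\sqrt{y(1-y)}\,\mathcal W'\in L^2(0,1)$, then
\begin{multline*}
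-\frac1{\delta_2}\Big(\int_0^1(\mathcal W^2+2\mathcal W)\Big)^2+(1+\delta_2)\int_0^1\mathcal W^2+\frac23\int_0^1\mathcal W^3+\delta_2\int_0^1|\mathcal W|^3\\
\le(1-\delta_2)\int_0^1y(1-y)|\mathcal W'|^2 .
\end{multline*}
\end{lemma}

\subsection{Times of large dissipation}
Suppose that $\int_Wd\ge1$. By \eqref{id},
\begin{multline*}
\frac{dF_r}{dt}=\Psi'-(\sigma+\omega)Y+\int a'J\\
+\int_\ell^\infty a\Big(-\tht d+\ut'\Sigma+\tht'\frac Q\theta-\ut'(p-\pt)-\pt'\psi\Big).
\end{multline*}
On $W$ we have $p\le C\theta$, $|\Sigma|\le C\sqrt{d\theta}$ and $|Q/\theta|\le C\sqrt d$. The integral of $\theta^2+u^4+H$ over each unit interval of $W$ is bounded. The suprema of $a'+|V'|$ over consecutive unit intervals have sum $o(1)$. Hence
\[
\frac{dF_r}{dt}\le\Psi'-\omega Y-c\int_\ell^\infty d+o(1)\Big(1+\Big(\int_Wd\Big)^{1/2}\Big).
\]
So \eqref{Ca}--\eqref{Cc} hold with $\Pc=\omega Y+\int_\ell^\infty d\ge1$.

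\subsection{Times of small dissipation}
Suppose now that $\int_Wd<1$. Then
\begin{equation}\label{sup}
\sup_W(|\psi|+|\zeta|)=o(1).
\end{equation}
Indeed, let $\rho>0$ be small. In each unit interval, the set where $|\theta-\theta_+|\ge\rho$ satisfies $\int(1+v)\le C\delta/\rho^2$. If $\delta\ll\rho^4$, then \eqref{sob} prevents $|\theta-\theta_+|$ from rising from $\rho$ to $2\rho$. The same argument then applies to $u$.

Where $V$ is the exact profile or a constant, use \eqref{id2} together with $\ut_t+\pt_x=\tilde\Sigma_x$ and $\st_t=(\tilde Q/\tht)_x+\tilde d$. On $r\le|\xi|\le r+1$ these equations and $\vt_t=\ut_x$ hold up to $\mathfrak e$. Their residuals multiply functions that are bounded in $L^1$ there. Integrating the terms $\tilde\Sigma_x\psi$ and $(\tilde Q/\tht)_x\zeta$ by parts, we obtain, as in \cite{EEK,KVWNSF},
\begin{align*}
\frac{dF_r}{dt}={}&\Psi'-\omega Y+\int a'\big((p-\pt)\psi-\sigma H\big)-\int a\big(\ut'p(U|V)+\sigma\st'\theta(U|V)\big)\\
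&-\int a'\Big((\Sigma-\tilde\Sigma)\psi+\Big(\frac Q\theta-\frac{\tilde Q}{\tht}\Big)\zeta\Big)+\int_\ell^\infty a\mathcal V+\mathfrak e .
\end{align*}
Here, with $(w_1,w_2)=(\psi,\zeta)$ and $(z_1,z_2)=(\ut,\tht)$,
\[
\mathcal V=\sum_{i=1}^2\Big[-\frac{\tht}\theta n_iw_{i,x}^2+z_i'w_{i,x}\Big(n_i+\tilde n_i-2\frac{\tht}\theta n_i\Big)+(z_i')^2\zeta\Big(\frac{n_i}\theta-\frac{\tilde n_i}{\tht}\Big)\Big].
\]
Outside $W$ we have $\mathcal V=-\tht d$. On $W$, the lower bound on $v$ and \eqref{sup} give
\[
v\big(|n_i-\tilde n_i|^2+\zeta^2\big)+|p(U|V)|+|\theta(U|V)|\le CH .
\]
Put
\[
D=\int_W\frac{v_+}v\big(n_1^+\psi_x^2+n_2^+\zeta_x^2\big),\qquad D_o=\int_{(\ell,\infty)\setminus W}d .
\]
By \eqref{aV} and Lemma \ref{lemprof}, the viscous flux, the last two terms of $\mathcal V$, and the term with $\st'$ together contribute at most $C\sqrt{\lambda\e ED}+C\e^2E/\lambda+\mathfrak e$. Therefore
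\begin{equation}\label{red}
\frac{dF_r}{dt}\le\Psi'-\omega Y-cD_o-D+\mathcal B+o(1)\Big(D+\frac\e\lambda E\Big)+\mathfrak e,
\end{equation}
where
\[
\mathcal B=\int a'\big((p-\pt)\psi-\sigma H\big)+\int a|\ut'|\,p(U|V).
\]

We take $\Pc=\omega Y+D_o+D+(\e/\lambda)E$. Then \eqref{Cb} holds because $|V'|\le C\e^2$. Next, $a'\ge c\lambda\e$ for $|\xi|\le L$, and $\int_Wv\le Cr$. Hence
\[
\int_{|\xi|\le L}H\le C\e^{-2}\Pc,\qquad \sup_W(\psi^2+\zeta^2)\le C\e^{-2}\Pc+CrD,
\]
which gives \eqref{Cc}. It remains to prove \eqref{Ca}.

\subsection{Expansion of the hyperbolic terms}
Let $Z=(\varphi+\psi/\sigma_*,\ \zeta-b\psi)$ and $N=\min(|Z|^2,|Z|)$. On $W$ we claim that
\begin{gather}
(p-\pt)\psi-\sigma H\le-cN+\tfrac23A\psi^3+o(1)|\psi|^3+C\e\psi^2,\label{ex1}\\
|H-\psi^2|+|p(U|V)-A\psi^2|\le o(1)\psi^2+C\big(|\psi|\sqrt N+N\big),\label{ex2}
\end{gather}
and that, for $|\xi|\le r$,
\begin{equation}\label{ex3}
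\big|-\ut'\psi+\pt'\varphi-\tht'(s-\st)-2\e k'\psi\big|\le\e k'\big(o(1)|\psi|+C\sqrt N+CN\big).
\end{equation}
If $|\varphi|$ exceeds a fixed small constant, then $H$ and $N$ are comparable and bounded below, while $p$ is bounded. The claims then follow from \eqref{sup}.

Otherwise they follow from Taylor's formula and \eqref{prof}. We give the coefficients in \eqref{ex1}. At $V=U_+$ and $\sigma=\sigma_*$, the quadratic part of $\sigma H-(p-\pt)\psi$ is that of
\[
\frac{(\sigma_*\psi-(p-\pt))^2}{2\sigma_*}+\frac{\sigma_*\theta_+}{2\gamma c_v}(s-\st)^2 ,
\]
which is a positive definite form in $Z$. For $s=\st$ and $\varphi=-\psi/\sigma_*$, we have
\[
p-\pt=\sigma_*\psi+A\psi^2+O(\psi^3),\qquad \sigma_*H=\sigma_*\psi^2+\tfrac13A\psi^3+O(\psi^4).
\]
This gives the coefficient $\frac23A$. The cubic terms that contain $Z$ are absorbed by Young's inequality. Passing from $(U_+,\sigma_*)$ to $(V,\sigma)$ changes the coefficients by $O(\e)$. This proves the claims.

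In particular $\mathcal B\le o(1)E$. If $E\ge C_0\e^2/\lambda$ with $C_0$ large, then \eqref{Ylow} gives $Y\ge E/4\ge\e^2$. So $\omega Y\ge\sigma E/8$, and \eqref{Ca} follows from \eqref{red}. We may therefore assume that
\begin{equation}\label{Esmall}
E\le C_0\e^2/\lambda .
\end{equation}
Then $|Y|\le C\e^2/\lambda$, and consequently $\omega Y\ge c\lambda Y^2/\e^2$.

\subsection{Reduction to one function}
Since $v$ may be large, $D$ controls only averages of the gradients. For $|\xi|\le r$ we set
\[
w(\xi)=\int_{\xi-1/2}^{\xi+1/2}w_0,\qquad w_0=\frac{n_1^+\psi+bn_2^+\zeta}{n_*},
\]
and we extend $w$ continuously by constants. We have $n_*w_{0,x}^2\le n_1^+\psi_x^2+n_2^+\zeta_x^2$. The integral of $v$ over a unit interval of $W$ is $v_++o(1)$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{Dw}
n_*\int_\RR|w'|^2\le(1+o(1))D,\qquad \int_{-r}^r|w-w_0|^2\le CD .
\end{equation}
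Also $|w_0-\psi|^2\le CN$. Write $\|w\|^2=\int k'w^2$ and
\[
G=\int a'N,\qquad G_1=\lambda\int_{-r}^rk'\big(N+|\psi-w|^2\big),\qquad E_f=\int f'H .
\]
The values of $k'$ on a unit interval are comparable. By \eqref{Esmall} and \eqref{Dw},
\begin{equation}\label{G1}
\lambda\|w\|^2+G_1\le C\e^2/\lambda,\qquad G_1\le C(G+\lambda\e D).
\end{equation}

We first dispose of the part $f$ of the weight. Its total variation is $\lambda_f\le2\e^{1/2}|\log\e|^2$. The number $M=\sup_{|\xi|\le r_0}|\psi|$ satisfies $M^2\le C(E/\lambda+r_0D)$. By \eqref{Esmall} and \eqref{ex2},
\begin{equation}\label{flat}
\begin{gathered}
\int f'|\psi|^3\le CM^2\sqrt{\lambda_fE}\le o(1)\Big(\frac\e\lambda E+D\Big),\\
\frac\e\lambda E_f\le C\frac\e\lambda(G+\lambda_fM^2)\le o(1)\Big(G+\frac\e\lambda E+D\Big).
\end{gathered}
\end{equation}
Since $E\le C(\lambda\|w\|^2+G_1)+E_f+\mathfrak e$, it follows that
\begin{equation}\label{Ew}
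\frac\e\lambda E\le C\e\|w\|^2+o(1)(G+D)+\mathfrak e .
\end{equation}

Let $\mathcal R$ denote any quantity bounded by
\[
o(1)\Big(G+D+\e\|w\|^2+\lambda\int k'|w|^3\Big)+\mathfrak e .
\]
We replace $\psi$ by $w$ in \eqref{ex1} and \eqref{ex2}. By \eqref{sup} and Young's inequality, $|\psi^3-w^3|\le o(1)(|\psi-w|^2+|w|^3)$. In the second integral of $\mathcal B$, the terms with $N$ and $\psi-w$ carry the factor $\e/\lambda$ relative to $G_1$. Using \eqref{G1}--\eqref{Ew}, we get
\begin{equation}\label{Bw}
\mathcal B\le-cG+\frac23A\lambda\int k'w^3+A\e\|w\|^2+\mathcal R .
\end{equation}
Likewise, let $Y_0=\int k'(\lambda w^2+2\e w)$. By \eqref{ex2}, \eqref{ex3} and \eqref{G1},
\[
|Y-Y_0|\le o(1)\e\|w\|+C\e\sqrt{G_1/\lambda}+E_f+\mathfrak e .
\]
Since $E_f\le C\e^2/\lambda$, \eqref{flat} shows that $(Y-Y_0)^2/\e=\mathcal R$.

\subsection{Conclusion}
Define $\mathcal W$ on $(0,1)$ by $\mathcal W(k(\xi))=(\lambda/\e)w(\xi)$. By \eqref{G1}, $\int_0^1\mathcal W^2\le C_1$ with $C_1$ independent of $\delta$ and $\e$. Let $\delta_2$ be given by Lemma \ref{lemKV}. Since $\lambda/\e\to\infty$,
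\[
\frac12\omega Y\ge\frac{2A}{\delta_2\e}Y^2\ge\frac{A\e^3}{\lambda^2}\,\frac1{\delta_2}\Big(\int_0^1(\mathcal W^2+2\mathcal W)\Big)^2-\mathcal R .
\]
By \eqref{prof}, \eqref{Dw} and \eqref{Bw},
\begin{gather*}
\Big(1-\frac{\delta_2}2\Big)D\ge\frac{A\e^3}{\lambda^2}(1-\delta_2)\int_0^1y(1-y)|\mathcal W'|^2,\\
\mathcal B\le-cG+\frac{A\e^3}{\lambda^2}\int_0^1\Big(\mathcal W^2+\frac23\mathcal W^3\Big)+\mathcal R .
\end{gather*}
Inserting these bounds in \eqref{red} and applying Lemma \ref{lemKV}, we obtain
\[
\frac{dF_r}{dt}\le\Psi'-\frac12\omega Y-c(D_o+G)-\frac{\delta_2}2D-A\delta_2\Big(\e\|w\|^2+\lambda\int k'|w|^3\Big)+\mathcal R .
\]
For small $\delta$ and $\e$, the term $\mathcal R$ is absorbed, apart from $\mathfrak e$. With \eqref{Ew}, this proves \eqref{Ca}.\qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}
The function $U(t,x)=U^\nu(\nu t,\nu x)$ solves \eqref{sys}. This scaling divides $T$, $X$ and all relative entropies by $\nu$, and it leaves $m$ unchanged. So we may assume that $\nu=1\le T$. Let $\e_0$ be the threshold of Theorem \ref{thm3}, and let $\Ec_0$ be the initial relative entropy. Constants may now depend on the Riemann solution.

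\subsection{Proof of Theorem \ref{thm1}}
By symmetry we consider a $3$-shock. We apply Theorem \ref{thm3} with $\ell=0$. On $x<0$, \eqref{id} with $V=U_-$ gives
\[
\int_{-\infty}^0H(U(t)|U_-)\,dx\le\Ec_0-\Psi(t).
\]
Add this to \eqref{hl1} and take the supremum in $t$. The flux $\Psi$ cancels, and the last term of \eqref{hl1} is absorbed. Thus the integral above, $F$ and $\Pi$ are all bounded by $C(\Ec_0+1)$. Now \eqref{hl2} and \eqref{hl3} give \eqref{main1}.\qed

\subsection{Proof of Theorem \ref{thm2}}
Let $U_1$ and $U_2$ be the states to the left and right of the contact discontinuity at $x=0$. They have the same velocity and pressure. Put $\ell=\sqrt{mT}+C_2m$, with $C_2\ge1$ to be chosen.

On $[-\ell,\ell]$, let $V$ have this velocity and pressure, with $\tht$ affine from $\theta_1$ to $\theta_2$. If the $3$-wave is a shock, we apply Theorem \ref{thm3} on $(\ell,\infty)$. Otherwise we set $V(t,x)=\bar U(t+\ell,x-\ell)$ there. We treat $(-\infty,-\ell)$ symmetrically. Let $\mathcal O$ be the interval on which $V$ has now been defined, and put
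\[
\mathcal A=\sup_{t\le T}\Big(\int_{\mathcal O}H(U|V)+\frac12\int_0^t\!\!\int_{\mathcal O}\tht d+\sum_{\text{shocks}}(F+\Pi)\Big)<\infty .
\]

We have $|Q/\theta|\le C\sqrt{mdp}$. In a rarefaction $V$ solves \eqref{Euler} with $\st$ constant. So Lemma \ref{lemid} and \eqref{pS} give, on $\mathcal O$,
\begin{equation}\label{mid}
H_t+J_x\le-\tfrac12\tht d-\ut_x\,p(U|V)+Cm|V_x|^2p .
\end{equation}

In a rarefaction fan, $|V_x|\le C\ut_x\le C/(t+\ell)$. The second term on the right of \eqref{mid} therefore has a good sign, as in \cite{CFL}. By \eqref{change}, $p\le p(U|V)+C(1+H)$. If $C_2$ is large, the last two terms of \eqref{mid}, integrated over the fans, contribute at most $Cm(T+\mathcal A)/\ell$.

For the contact region we need a bound on the pressure. Let $\Lambda$ be a large multiple of $T+\ell+\Ec_0+\mathcal A$. By \eqref{hl3}, all the shifted waves stay in $|x|\le\Lambda$. By \eqref{hl2}, Lemma \ref{lemB} applies on $[\Lambda,2\Lambda]$ with the state $U_R$ and $t_0=0$. Since $\int_{-\Lambda}^{2\Lambda}|u-u_R|\le C\Lambda$, \eqref{B} gives $|B|\le C\Lambda$ on $[0,T]\times[-\ell,\ell]$. By \eqref{pS},
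\[
m\int_0^T\!\!\int_{-\ell}^\ell|V_x|^2p\le\frac{Cm}{\ell^2}(\mathcal A+\ell\Lambda)\le\frac{Cm}\ell(T+\ell+\Ec_0+\mathcal A).
\]

We integrate \eqref{mid} and add \eqref{hl1} for each shock. The fluxes at $x=\pm\ell$ cancel, and we find
\[
\mathcal A\le C(\Ec_0+\ell)+\frac25\mathcal A+\frac{Cm}\ell(T+\ell+\Ec_0+\mathcal A),
\]
with $C$ independent of $C_2$. For large $C_2$ this gives $\mathcal A\le C\Ec$.

Finally, consider the reference made of $V$ and the shifted shocks. By \eqref{hl3}, its squared $L^2$ distance from $\bar U(t)$ is at most $C(\Ec+\sqrt{T\Ec})$. With \eqref{hl2} and \eqref{change}, this proves \eqref{main2}.\qed

\end{document}
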